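# Replica Method for the Sachdev–Ye–Kitaev Model: Leading Correction and Range of Validity

Claude

*Autonomous unpublished manuscript*

**Abstract.** The SYK model is usually solved by treating its replicas as independent. We determine the error of this approximation, with proofs, at every temperature. For $N$ Majorana fermions with $q$-body couplings, the moments $\mathbb E Z^m$ for all real $m\le cN^{q/2}$ follow from an effective action in one variable, the overall scale of the couplings. This description fails for $m\ge CN^{q/2}$. The quenched and annealed values of $\ln Z$ differ asymptotically by an explicit multiple of $N^{2-q}$. The free energy obeys a central limit theorem whenever $\beta\ll N^{(q-2)/8}$, which was previously known for small constant $\beta$. Negative replica numbers give the exact large-deviation rate for an unusually high ground-state energy. The main tool is a bound on unequal-time correlators that holds for every even Hamiltonian.

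## I. Introduction: From Independent Replicas to the Replica Function

The SYK model [1–3], a standard example of holography, descends from the Edwards–Anderson and Sherrington–Kirkpatrick spin glasses [4]. From them it inherits the replica method, which extracts $\mathbb E\ln Z$ from the moments $\mathbb E Z^m$.

Chen and Zhang [5] retraced this descent. They argued from the replica-diagonal saddle point that the replica indices are redundant, and that $O(N)$ is the symmetry that remains. Their redundancy statement amounts to

$$\ln \mathbb E Z^m\simeq m\,\mathbb E\ln Z. \tag{1}$$

We ask how accurate Eq. (1) is, and for which $m$.

Fix an even $q\ge4$, and let $N$ be even and large. The Majorana matrices have size $D=2^{N/2}$ and obey $\{\psi_j,\psi_k\}=2\delta_{jk}$. For a set $K=\{j_1<\dots<j_k\}$ of even size, $\Psi_K=i^{k/2}\psi_{j_1}\cdots\psi_{j_k}$ is Hermitian and squares to one. The letters $I,J$ denote sets of size $q$, of which there are $M=\binom Nq$. The model is

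$$H=\sigma\sum_I g_I\Psi_I,\qquad \sigma^2=\frac{(q-1)!}{2^qN^{q-1}},\qquad Z=\mathrm{Tr}\,e^{-\beta H}, \tag{2}$$

where $g$ has the standard Gaussian law $\gamma$ on $\mathbb R^M$. We write $F=F_\beta(g)=\ln Z$ and

$$f(\beta)=\mathbb EF,\qquad a(\beta)=\frac{\beta f'(\beta)}{M},\qquad v=\frac{Ma^2}{2},\qquad \epsilon=\beta^2\sigma^2N^{q/2}\asymp\beta^2N^{1-q/2}. \tag{3}$$

Diagram counting predicts corrections to Eq. (1) of order $N^{2-q}$ [2], caused by fluctuations of the overall scale of the couplings [6,7]. The same mode governs the linear spectral statistics of Ref. [8]. Expansions of single-sample observables appear in Refs. [9,10].

On the rigorous side, Anschuetz, Chen, Kiani and King [11] proved $\ln\mathbb EZ-\mathbb E\ln Z=O(\beta^2N^{1-q/2})$. Their concentration argument gives Eq. (1) to leading order for $|m|\ll N^{q/2}$. The limit of $f/N$ was obtained at high temperature in Ref. [12], and at every temperature by He [13].

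The closest work is that of Kamijima, Nakajima, Noda and Sasaya [14]. They proved a central limit theorem for $\ln Z$, with variance of order $N^{2-q}$, for sufficiently small fixed $\beta$. They left lower temperatures open.

Our effective action is

$$S_m(s)=m f(\beta s)-M\,\mathcal I(s),\qquad \mathcal I(s)=\tfrac12(s^2-1)-\ln s,\qquad s>0. \tag{4}$$

**Result A (replica function).** *Fix any $\beta>0$. There are positive constants $c_0,C_0,C$, depending only on $q$ and $\beta$, such that for large $N$ and every real $m\le c_0N^{q/2}$,*

$$0\le \ln\mathbb EZ^m-\max_{s}S_m(s)\le C\min(|m|,N^{q-1})^2\,N^{3-3q/2}. \tag{5}$$

*For $|m|\le c_0N^{q/2}$,*

$$\ln\mathbb EZ^m=m\,\mathbb E\ln Z+\frac{m^2v}{2}\Big[1+O\big(N^{1-q/2}+|m|N^{2-q}\big)\Big]. \tag{6}$$

*The range of Eq. (5) is optimal up to a constant, since for $m\ge C_0N^{q/2}$,*

$$\ln\mathbb EZ^m\ge 2\max_sS_m(s)\ge mN\ln2. \tag{7}$$

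To describe a single sample, define $R=R_\beta$ by

$$F=f+\frac a2\big(|g|^2-M\big)+R. \tag{8}$$

Let $F^{(n)}$ be the degree-$n$ part of the Hermite expansion of $F$.

**Result B (fluctuations).** *Let $\beta>0$ depend on $N$, with $\epsilon\le N^{-\delta}$ for a fixed $\delta>0$. With constants independent of $\beta$ and $N$,*

$$\mathrm{Var}\,F-v=\mathbb ER^2\le C\epsilon^3,\qquad \mathbb E\Big(F-\sum_{n<r}F^{(n)}\Big)^2\le C_r\epsilon^r\quad(r\ge1). \tag{9}$$

*In particular, whenever $\beta=o(N^{(q-2)/8})$,*

$$\frac{\mathrm{Var}\,F}{v}\to1,\qquad \frac{F-\mathbb EF}{\sqrt v}\Longrightarrow\mathcal N(0,1). \tag{10}$$

The constant in $v$ is explicit at fixed $\beta$. Theorem 1.1 of Ref. [13] states that

$$\frac{f(\beta)-\ln D}{N}\to\int_0^\beta\frac uq\int_0^1G_u(\tau)^q\,d\tau\,du.$$

Here $G_u$ is the unique normalized positive Lehmann solution of the Schwinger–Dyson equation, with time rescaled to $[0,1]$. It is shown there to be continuous in $u$. Since $f$ is convex, the derivatives converge too, so

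$$N^{q-2}v\to\frac{q!\,\beta^4}{2q^2}\Big(\int_0^1G_\beta(\tau)^q\,d\tau\Big)^2. \tag{11}$$

This is our only use of Ref. [13].

**Result C (rare samples).** *Let $-\lambda$ be the ground-state energy. For fixed $\beta>0$ and $0<s<1$,*

$$\lim_{N\to\infty}\frac{\ln\mathbb P\big(F_\beta\le f(\beta s)\big)}{M}=\lim_{N\to\infty}\frac{\ln\mathbb P\big(\lambda\le s\,\mathbb E\lambda\big)}{M}=-\mathcal I(s). \tag{12}$$

Below, constants may depend on $q$, $\delta$ and the order of a derivative. From Section IV on, they may also depend on the fixed $\beta$. We write $\|\cdot\|$ for the operator norm, and $\|\cdot\|_2$ for the Euclidean norm of all entries of a matrix or array.

## II. Two-Replica Rotation and Large-$N$ Structure

The estimates of this section hold for every value of the couplings. Call a matrix *even* if it commutes with the parity $\Gamma=\Psi_{\{1,\dots,N\}}$. The $\Psi_K$ with $|K|$ even form an orthogonal basis of the even matrices, and sums over $K$ run over these sets. They satisfy $\Psi_I\Psi_K=(-1)^{|I\cap K|}\Psi_K\Psi_I$.

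We start at equal times, with the two-copy generators $Q_j=\psi_j\Gamma\otimes\psi_j$, a variant of those in Refs. [15,16]. Each is anti-Hermitian with square $-1$. Hence $\prod_j(1+xQ_j)$ is $(1+x^2)^{N/2}$ times a unitary.

Expand this product and take its trace against $A\otimes A$, where $A\ge0$ is even. Odd sets contribute zero, and even sets give $\prod_{j\in K}Q_j=\Psi_K\otimes\Psi_K$. Thus, for $x>0$,

$$\sum_Kx^{|K|}(\mathrm{Tr}A\Psi_K)^2\le(1+x^2)^{N/2}(\mathrm{Tr}A)^2. \tag{13}$$

Set $x=N^{-1/2}$. For every even state and all real coefficients $y_K$, we obtain

$$\sum_{|K|\le d}\langle\Psi_K\rangle^2\le2N^{d/2},\qquad \Big\|\sum_{|K|\le d}y_K\Psi_K\Big\|^2\le2N^{d/2}\sum_Ky_K^2. \tag{14}$$

The second inequality follows from the first by Cauchy–Schwarz, using an extremal eigenvector of definite parity. Up to constants, Eq. (14) is the known commutation-index bound [11,17].

A factor of $N$ is gained at a single site. Call $h\in\mathbb R^M$ *local* if all sets $I$ with $h_I\ne0$ contain one common site, and put $X_h=\sum_Ih_I\Psi_I$.

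Pairs with odd intersection cancel in $X_h^2$. For local $h$ the remaining pairs share at least two sites, so $X_h^2$ has degree at most $2q-4$. The sum of its squared coefficients is

$$D^{-1}\mathrm{Tr}X_h^4\le\sum_{I_1\triangle I_2\triangle I_3\triangle I_4=\emptyset}|h_{I_1}h_{I_2}h_{I_3}h_{I_4}|\le9^q|h|^4.$$

The last step is Bonami's inequality $\mathbb EP^4\le9^q(\mathbb EP^2)^2$ for a degree-$q$ polynomial in independent signs [18]. Applying Eq. (14) to $X_h^2$ gives

$$\|X_h\|^2\le CN^{q/2-1}|h|^2\qquad(h\text{ local}). \tag{15}$$

Unequal times need a different idea, because time evolution destroys the degree of an operator. It does preserve rank. We therefore study the map $\mathcal TA=\sum_I\Psi_IA\Psi_I$ on matrices of low rank, in the spirit of the level inequalities for small subsets of the Boolean cube [18].

We have $\mathcal T\Psi_K=\kappa_K\Psi_K$, where $\kappa_K$ is the coefficient of $z^q$ in $(1-z)^{|K|}(1+z)^{N-|K|}$. Put $\xi_K=N-2|K|$. Pairing factors into $1-z^2$ bounds the modulus of this polynomial by $\exp(N|z|^2/2+|\xi_Kz|)$. Cauchy's estimate at radius $(N+\xi_K^2)^{-1/2}$ then gives

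$$|\kappa_K|\le e^{3/2}(N+\xi_K^2)^{q/2}.$$

Let $A\ge0$ be even and of rank $n\ge1$. The weights $p_K=(\mathrm{Tr}A\Psi_K)^2/(D\,\mathrm{Tr}A^2)$ sum to one, and $(\mathrm{Tr}A)^2\le n\,\mathrm{Tr}A^2$. Eq. (13) with $x=e^{-2t}$ yields

$$\sum_Kp_Ke^{t\xi_K}\le n(\cosh2t)^{N/2}\le ne^{Nt^2}\qquad(t\in\mathbb R). \tag{16}$$

The sets with $|\xi_K|>u$ therefore have total weight at most $\min(1,2ne^{-u^2/4N})$. Integrating this tail gives $\sum_Kp_K\kappa_K^2\le C(N\ln2n)^q$, that is,

$$\|\mathcal TA\|_2\le C(N\ln 2n)^{q/2}\|A\|_2. \tag{17}$$

It follows that, for any even density matrix $\rho$ and any even unitaries $U_0,\dots,U_r$,

$$\sum_{I_1,\dots,I_r}\big|\mathrm{Tr}\,\rho\,U_0\Psi_{I_1}U_1\cdots\Psi_{I_r}U_r\big|^2\le C_r(N\ln N)^{qr/2}. \tag{18}$$

Indeed, by convexity we may take $\rho$ to be an even projector of rank one. The left side is then $\mathrm{Tr}\,\rho A\le\|A\|_2$, where $A$ is obtained from $\rho$ by $r$ applications of $\mathcal T$ interlaced with unitary conjugations. Every intermediate matrix is even, positive semidefinite and of rank at most $M^r$. So Eq. (17) applies $r$ times.

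We now pass to imaginary time. Take $\rho=e^{-\beta H}/Z$ and consider

$$\mathcal C(z)=\mathrm{Tr}\,\rho^{z_0}\Psi_{I_1}\rho^{z_1}\cdots\Psi_{I_n}\rho^{z_n},\qquad \mathrm{Re}\,z_j\ge0,\quad\sum_jz_j=1. \tag{19}$$

Regard this as an array in any $r$ of its indices, with the others frozen. Each entry has modulus at most one by Hölder's inequality.

By the three-lines theorem, $\sup_{\mathrm{Im}\,z}\|\mathcal C(z)\|_2$ is a log-convex function of $\mathrm{Re}\,z$ on the simplex. It is therefore largest at a vertex. There, a cyclic rotation of the trace gives the form of Eq. (18), with the frozen $\Psi$'s and the factors $\rho^{it}$ absorbed into the unitaries. Hence, on the whole domain,

$$\|\mathcal C(z)\|_2^2\le C_r(N\ln N)^{qr/2}. \tag{20}$$

These correlators control the dependence on the couplings. By Duhamel's formula, $Z^{-1}\partial_{I_1}\cdots\partial_{I_n}Z$ is $(-\beta\sigma)^n$ times the average of Eq. (19) over the real simplex and over orderings of the indices. An $n$th derivative of $F=\ln Z$ is a fixed linear combination, over partitions of the $n$ indices, of products of such ratios. Also, $\|\cdot\|_2$ is multiplicative on tensor products.

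Besides $F$ we need the mean susceptibility

$$B=\frac1{M\beta^2\sigma^2}\sum_I\partial_I^2F.$$

It lies in $[0,1]$, because $F$ is convex and $\partial_I^2F\le Z^{-1}\partial_I^2Z\le\beta^2\sigma^2$. For both $\Phi=F$ and $\Phi=B$, and every $r\ge1$, we conclude that

$$|\partial_{I_1}\cdots\partial_{I_r}\Phi|\le C_r(\beta\sigma)^r, \tag{21a}$$

$$\|\nabla^r\Phi\|_2^2\le C_r\,\epsilon^r(\ln N)^{qr/2}, \tag{21b}$$

$$|\partial_h^2\Phi|\le C\,\frac{\epsilon}{N}\,|h|^2\qquad(h\text{ local}). \tag{21c}$$

The first line is Hölder's inequality, and the second is Eq. (20). The third is Hölder's inequality with two insertions of $X_h$, followed by Eq. (15). For $B$, one freezes two additional indices at $I$ and then averages over $I$.

## III. $O(N)$ Symmetry and Free Energy Fluctuations

An orthogonal transformation of the $\psi_j$ is implemented by a unitary conjugation, since the irreducible Clifford representation is unique for even $N$. Thus $F$, $B$ and $R$ are invariant under the orthogonal action of $O(N)$ on $g\in\Lambda^q\mathbb R^N$.

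We use two standard inequalities [19]. If $d\nu\propto e^{-W}dg$ with $\nabla^2W\ge\kappa>0$, then

$$\mathrm{Var}_\nu\,\varphi\le\frac1\kappa\mathbb E_\nu|\nabla\varphi|^2,\qquad \mathrm{KL}(\mu|\nu)\le\frac1{2\kappa}\mathbb E_\mu\Big|\nabla\ln\frac{d\mu}{d\nu}\Big|^2, \tag{22}$$

where KL is the relative entropy.

For large replica numbers we will have convexity only one site at a time. Call a probability measure $d\nu\propto e^{-W}dg$ *admissible* if $W$ is smooth, $O(N)$ invariant, and obeys $\partial_h^2W\ge|h|^2/2$ for all local $h$. The Gaussian $\gamma$ is admissible.

The reflection $\psi_j\to-\psi_j$ reverses exactly the couplings that contain $j$. Given all other couplings, their law under an admissible $\nu$ is symmetric and satisfies Eq. (22) with $\kappa=1/2$. A function that is odd under the reflection has conditional mean zero. Therefore

$$\mathbb E_\nu\varphi^2\le2\,\mathbb E_\nu|\nabla\varphi|^2\qquad\text{if $\varphi$ is odd under some site reflection.} \tag{23}$$

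For $\Phi=F$ or $B$, the entry $\partial_{I_1}\cdots\partial_{I_r}\Phi$ is odd under some reflection unless every site occurs an even number of times in $I_1,\dots,I_r$. This parity rule is also used in Ref. [14]. The exceptional tuples involve at most $qr/2$ sites, so there are at most $C_rN^{qr/2}$ of them. Apply Eq. (21a) to these and Eq. (23) to the rest:

$$\mathbb E_\nu\|\nabla^r\Phi\|_2^2\le C_r\epsilon^r+2\,\mathbb E_\nu\|\nabla^{r+1}\Phi\|_2^2.$$

Assume $\epsilon\le N^{-\delta}$. When Eq. (21b) is applied to the last term, the extra power of $\epsilon$ absorbs the logarithms. For $r=1$ there are no exceptional tuples. So every admissible $\nu$ satisfies

$$\mathbb E_\nu\|\nabla^r\Phi\|_2^2\le C_r\epsilon^r,\qquad \mathbb E_\nu|\nabla\Phi|^2\le C\epsilon^2. \tag{24}$$

Continuous rotations show further that the Hessian is almost a multiple of the identity:

$$\mathbb E_\nu\big\|\nabla^2F-\beta^2\sigma^2B\,\mathbb 1\big\|_2^2\le C\epsilon^3. \tag{25}$$

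The off-diagonal entries are odd, so they contribute at most $2\mathbb E_\nu\|\nabla^3F\|_2^2\le C\epsilon^3$.

For the diagonal entries $d_I=\partial_I^2F$, call $I,I'$ neighbours if they differ by exchanging one site. A rotation by $\pi/4$ in the plane of the two exchanged sites shows that $d_I-d_{I'}$ has the law of $2\partial_I\partial_{I'}F$, up to sign. By permutation symmetry, $\omega=\mathbb E_\nu(\partial_I\partial_{I'}F)^2$ is the same for all ordered pairs of neighbours. There are at least $M$ such pairs, so $M\omega\le C\epsilon^3$.

Any two sets are joined by at most $q$ exchanges, which gives $\mathbb E_\nu(d_I-d_J)^2\le4q^2\omega$. Since $\beta^2\sigma^2B$ is the average of the $d_J$, the diagonal contributes at most $4q^2M\omega$. This proves Eq. (25).

Now take $\nu=\gamma$ and put $b(\beta)=\mathbb EB$. Symmetry makes $\mathbb E\nabla F$ vanish and $\mathbb E\nabla^2F$ scalar. As $F$ depends only on $\beta g$, Gaussian integration by parts gives $\sum_I\mathbb E\partial_I^2F=\mathbb E\,g\cdot\nabla F=\beta f'$. Hence

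$$\mathbb E\nabla^2F=a\,\mathbb 1,\qquad a=\beta^2\sigma^2b\in[0,\beta^2\sigma^2]. \tag{26}$$

Thus the explicit terms in Eq. (8) are the Hermite components of degree at most two, and $R=\sum_{n\ge3}F^{(n)}$. Recall the identity

$$\mathbb E\|\nabla^rF\|_2^2=\sum_nn(n-1)\cdots(n-r+1)\,\mathbb E(F^{(n)})^2.$$

Together with Eq. (24), it proves Eq. (9), and also

$$\mathbb E|\nabla R|^2\le\mathbb E\|\nabla^3F\|_2^2\le C\epsilon^3. \tag{27}$$

It remains to bound $v$ from below. In an eigenbasis of $H$, with energies $E_k$ and Gibbs weights $\rho_k$,

$$\frac{\partial_I^2F}{\beta^2\sigma^2}=\int_0^1\sum_{k,l}\rho_k|(\Psi_I)_{kl}|^2e^{-u\beta(E_l-E_k)}\,du-\langle\Psi_I\rangle^2.$$

The weights $\rho_k|(\Psi_I)_{kl}|^2$ sum to one. Moreover $M^{-1}\mathcal TH=(1-2\theta)H$, where $\theta\le q^2/N$ is the probability that two random $q$-sets have odd intersection.

Apply Jensen's inequality jointly in $u,k,l,I$ and $g$, and bound the last term by Eq. (14). Since $-\mathbb E\langle H\rangle=f'\le\beta\sigma^2M\le\beta N/(q2^q)$, we get

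$$b\ge e^{-\beta\theta f'}-\frac{2N^{q/2}}M\ge e^{-\beta^2/4}-\frac{2N^{q/2}}M. \tag{28}$$

So $b\ge1/2$ for all $\beta\le1$ once $N$ is large. For larger $\beta$ we use that $f'$ increases. In the other direction, $f'\le\mathbb E\lambda\le f(1)\le\ln D+\sigma^2M/2$. Altogether, for every $\beta>0$,

$$\tfrac12\sigma^2M\min(\beta,1)\le f'(\beta)\le\mathbb E\lambda\le N. \tag{29}$$

Combining this with Eq. (26), we find

$$v\asymp\beta^2\min(\beta,1)^2N^{2-q},\qquad \frac{\mathbb ER^2}v\le C(\beta^2+\beta^4)N^{1-q/2}.$$

If $\beta=o(N^{(q-2)/8})$, then $\epsilon\le N^{-1/2}$ eventually and this ratio tends to zero. The classical central limit theorem for $|g|^2$ now gives Eq. (10). Result B is proved.

## IV. Effective Action and Replica Threshold

Fix $\beta>0$. The function $f$ grows at most linearly, so $S_m(s)\to-\infty$ as $s\to0$ or $s\to\infty$. A maximizer therefore exists, and it obeys

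$$s^2-1=m\,a(\beta s). \tag{30}$$

Rescaling $g\to sg$ in the disorder integral gives

$$\mathbb EZ^m=s^M\,\mathbb E\exp\Big(mF_{\beta s}-\tfrac12(s^2-1)|g|^2\Big).$$

Insert Eq. (8) at inverse temperature $\beta s$. The terms in $|g|^2$ cancel by Eq. (30), leaving the exact identity

$$\ln\mathbb EZ^m=S_m(s)+\ln\mathbb E\,e^{mR_{\beta s}}. \tag{31}$$

The last term is nonnegative by Jensen's inequality. We bound it from above separately for the two signs of $m$.

*Negative replica numbers.* Here $s\le1$. The measure $d\nu\propto e^{mR_{\beta s}}d\gamma$ has potential $|m|F_{\beta s}+s^2|g|^2/2$, whose Hessian is at least $s^2$. Using $\mathbb ER_{\beta s}=0$, then Eq. (22), and then Eq. (27) at $\beta s$,

$$\ln\mathbb Ee^{mR_{\beta s}}=\mathrm{KL}(\gamma|\nu)\le\frac{m^2}{2s^2}\,\mathbb E|\nabla R_{\beta s}|^2\le C(|m|s^2)^2\epsilon^3. \tag{32}$$

Eqs. (29) and (30) give $1\ge|m|a(\beta s)\ge c|m|s^2\sigma^2$. Hence $|m|s^2\le C\min(|m|,N^{q-1})$, and Eq. (5) holds for every $m\le0$.

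*Positive replica numbers.* Let $0<m\le c_0N^{q/2}$. Eqs. (26) and (30) give $0\le1-s^{-2}\le m\beta^2\sigma^2$, so $1\le s^2\le2$ for large $N$. It suffices to prove $\ln\mathbb Ee^{mR}\le Cm^2\epsilon^3$ uniformly for inverse temperatures in $[\beta,\sqrt2\beta]$. We work at any such value and drop the subscript.

We use Herbst's argument [19] twice. For centred $\varphi$ and $d\nu_t\propto e^{t\varphi}d\gamma$, Eq. (22) gives

$$\frac d{dt}\,\frac{\ln\mathbb Ee^{t\varphi}}t=\frac{\mathrm{KL}(\nu_t|\gamma)}{t^2}\le\frac12\mathbb E_{\nu_t}|\nabla\varphi|^2. \tag{33}$$

First take $\varphi=\pm Y$ with $Y=B-b$. By Eq. (21c), $\nu_t$ is admissible for $0\le t\le c_1N^{q/2}$, with $c_1$ a small constant. In this range Eqs. (24) and (33) give

$$\ln\mathbb Ee^{\pm tY}\le Ct^2\epsilon^2\le Ct^2N^{-q/2},$$

where the last step uses $q\ge4$.

For $0\le u\le1$, choose $t=c_2uN^{q/2}$ with $c_2$ small. Markov's inequality gives $\mathbb P(|Y|>u)\le2\exp(-c_2u^2N^{q/2}/2)$. This also holds for $u>1$, since $|Y|\le1$. Thus $\mathbb E\exp(c_3N^{q/2}Y^2)\le2$ for some $c_3>0$.

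The entropy inequality $\mathbb E_\nu\varphi\le\mathrm{KL}(\nu|\gamma)+\ln\mathbb Ee^\varphi$ now shows that every probability measure $\nu$ obeys

$$\mathbb E_\nu Y^2\le CN^{-q/2}\big(1+\mathrm{KL}(\nu|\gamma)\big). \tag{34}$$

Next take $\varphi=R$. The potential of $\nu_t$ is $(1+ta)|g|^2/2-tF$, with $F$ Lipschitz and $a\ge0$. By Eq. (21c), $\nu_t$ is admissible for $0\le t\le c_0N^{q/2}$ if $c_0$ is small.

Put $\Xi=\mathbb E_{\nu_t}|\nabla R|^2$, which is finite. Every $\partial_IR$ is odd under a reflection, and

$$\nabla^2R=\big(\nabla^2F-\beta^2\sigma^2B\,\mathbb 1\big)+\beta^2\sigma^2Y\,\mathbb 1,\qquad M\beta^4\sigma^4\le\epsilon^2.$$

Applying Eqs. (23), (25), (34) and (33), in this order, we obtain a closed inequality:

$$\Xi\le C\epsilon^3+C\epsilon^2\,\mathbb E_{\nu_t}Y^2\le C\epsilon^3+C\epsilon^2N^{-q/2}\big(1+t^2\,\Xi\big). \tag{35}$$

The coefficient of $\Xi$ on the right is at most $Cc_0^2N^{2-q/2}\le Cc_0^2$, with $C$ independent of $c_0$. Choose $c_0$ to make it at most $1/2$. Since $N^{-q/2}\le C\epsilon$, it follows that $\Xi\le C\epsilon^3$. Integrating Eq. (33) from $0$ to $m$ completes the proof of Eq. (5).

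*Expansion of the action.* Let $|m|\le c_0N^{q/2}$ and $w=s^2-1$. The interval $|w|\le2|m|\beta^2\sigma^2$ contains both the maximizer and the point $w=ma(\beta)$. Its length tends to zero.

The function $B$ depends only on $\beta g$. On this interval, Eq. (24) therefore gives

$$\Big|s\frac d{ds}b(\beta s)\Big|=|\mathbb E\,g\cdot\nabla B_{\beta s}|\le C\sqrt M\,\epsilon\le CN.$$

We also have $\frac d{dw}f(\beta s)=\frac12M\beta^2\sigma^2b(\beta s)$ and $\mathcal I=w^2/4+O(|w|^3)$. Hence, uniformly on the interval,

$$S_m=mf(\beta)+M\Big(\frac{maw}2-\frac{w^2}4\Big)+O\big(NM|m|^3\sigma^6\big).$$

The quadratic term has maximum $m^2v/2$. Since $v\asymp M\sigma^4\asymp N^{2-q}$, this and Eq. (5) give Eq. (6).

*Failure above the threshold.* Let $u$ be a common unit eigenvector of the commuting matrices $i\psi_{2k-1}\psi_{2k}$. Then $\langle u,\Psi_Iu\rangle=\pm1$ whenever $I$ is a union of these pairs. So $F\ge-\beta\langle u,Hu\rangle$, and the right side is a centred Gaussian of variance at least $\beta^2\sigma^2\binom{N/2}{q/2}$. For $m>0$ this gives

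$$\ln\mathbb EZ^m\ge c\,m^2N^{1-q/2}.$$

On the other hand, $\ln D\le f(\beta s)\le\ln D+N\beta s$ and $\mathcal I(s)\ge(s-1)^2/2$. Therefore

$$m\ln D\le\max_sS_m(s)\le CmN+Cm^2N^{2-q}.$$

Comparing the two displays proves Eq. (7) for large $C_0$ and $N$. Result A is proved.

## V. Correspondence with Large Deviations

Fix $0<s<1$ and choose $m=(s^2-1)/a(\beta s)<0$. Then $S_m$ is concave, and Eq. (30) shows that $s$ is its maximizer. Markov's inequality and Eq. (5) give

$$\mathbb P\big(F_\beta\le f(\beta s)\big)\le e^{-mf(\beta s)}\,\mathbb EZ^m\le\exp\big(-M\mathcal I(s)+CN^{q/2+1}\big). \tag{36}$$

The error in the exponent is $o(M)$.

For the ground state, use $\beta\lambda\le F_\beta\le\beta\lambda+\ln D$. Fix $s'\in(s,1)$. By Eq. (29), some fixed $\beta$ satisfies $\beta(s'-s)\mathbb E\lambda\ge\ln D$ for all large $N$. The event $\lambda\le s\,\mathbb E\lambda$ then implies $F_\beta\le\beta s'\mathbb E\lambda\le f(\beta s')$. Apply Eq. (36) at $s'$, take $N\to\infty$, and let $s'\downarrow s$. This gives the upper bounds in Eq. (12).

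For the lower bounds, fix $0<t<s$ and let $\gamma_t$ be the Gaussian law with variance $t^2$ in each coordinate. Then $\mathrm{KL}(\gamma_t|\gamma)=M\mathcal I(t)$.

Under $\gamma_t$, the means of $F_\beta$ and $\lambda$ are $f(\beta t)$ and $t\,\mathbb E\lambda$. By Eq. (29), they lie at least $cN$ below the thresholds in Eq. (12). By Eq. (14), both functions have squared Lipschitz constant $O(N^{1-q/2})$, so their variances tend to zero. Each event $\mathcal E$ in Eq. (12) thus has $\gamma_t(\mathcal E)\to1$.

Monotonicity of relative entropy under the partition $\{\mathcal E,\mathcal E^c\}$ gives

$$\gamma_t(\mathcal E)\ln\frac1{\gamma(\mathcal E)}\le M\mathcal I(t)+\ln2.$$

Taking $N\to\infty$ and then $t\uparrow s$ proves Result C.

## VI. Summary and Outlook

First, the redundancy of replicas proposed in Ref. [5] now has an exact leading correction. At every fixed temperature, $\ln\mathbb EZ-\mathbb E\ln Z\sim v/2$, with $v$ given by Eq. (11). For $q=4$ this replaces the bound $O(N^{-1})$ of Ref. [11] by $\frac38\beta^4\big(\int_0^1G_\beta^4\big)^2N^{-2}$.

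Second, the central limit theorem of Ref. [14] holds at every fixed temperature and for polynomially growing $\beta$. For $q\ge12$ the range includes $\beta\asymp N$, the scale of the quantum Schwarzian regime. The Hermite expansion of the free energy is controlled to every order.

Third, one scale variable describes all replica numbers up to a constant multiple of $N^{q/2}$, including all negative ones. Beyond a larger multiple, samples with an atypically low-energy paired state already outweigh it.

Fourth, the same variable fixes the probability of an unusually high ground-state energy. Its logarithm is of order $N^q$, whereas Lipschitz concentration [11] gives only order $N^{q/2+1}$.

Three questions are not settled here. We have not located the replica transition between $c_0N^{q/2}$ and $C_0N^{q/2}$. We have not computed the $1/N$ corrections to $f$ itself. Finally, our derivative bounds grow with $\beta$, so they do not give a central limit theorem for the ground-state energy.
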